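\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\im}[1]{\langle #1\rangle}

\title{Tilings of the Sphere by Congruent Tiles of Arbitrarily Small Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\varepsilon>0$, the sphere is tiled by finitely many congruent copies of a compact set of diameter less than $\varepsilon$, which is the closure of its interior and has boundary of area zero. After the addition of a set of area zero, the tile is connected. This answers part (c) of Ruziewicz's Problem 60 in the Scottish Book for closed connected sets. The interior of the tile is not required to be connected.
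\end{abstract}

\tableofcontents

\section{Introduction}

The edge-to-edge tilings of the sphere by congruent polygons are now completely known. The case of triangles goes back to Sommerville \cite{so} and was settled by Ueno and Agaoka \cite{ua}. Cheung and Luk \cite{cl} treated the quadrilaterals with exactly two equal edges. The full lists for quadrilaterals and pentagons, the outcome of work by many authors, can be found in \cite{cly}, \cite{cly2}. There are also classifications that relax the edge-to-edge condition \cite{da} or allow curved edges \cite{jlwwy}. In the edge-to-edge lists, a large number of tiles occurs only in the earth map tilings and their modifications, where the tiles become thin but not short.

Whether congruent tiles can be small at all is an old question. In Problem 60 of the Scottish Book \cite{sb}, Ruziewicz asked whether, for every $\varepsilon>0$, the sphere is a union of finitely many closed, connected, congruent regions of diameter less than $\varepsilon$ with no common interior points. He proposed three versions, in which the boundaries are (a) polygons, (b) curves of finite length, (c) sets of measure zero. To our knowledge, no construction was known even for measurable tiles with no topological condition. Conley, Greb\'ik and Pikhurko \cite{cgp} showed that a generic tuple of rotations admits no measurable tile of any size.

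Our main result is that small congruent tiles exist.

\begin{theorem*}
For every $\varepsilon>0$, there is a compact set $T\subset\Sp^2$ of diameter less than $\varepsilon$, with boundary of area zero, such that finitely many rotated copies of $T$ cover $\Sp^2$ and have pairwise disjoint interiors. The tile can be taken to be the closure of its interior or, after adding a compact set of area zero, to be connected.
\end{theorem*}

Thus version (c) has a positive answer if a region means a closed connected set. We do not obtain a tile with connected interior, and the theorem does not decide versions (a) and (b).

Our tilings have a rotational symmetry of very large order $p$, as the earth map tilings do. Modulo this symmetry, a point can be covered in about $p$ ways, and this freedom gives an almost exact tiling. The main work is to make it exact. We place the tile in rosettes of $1,3,9,\dots$ copies, so that turning a piece of the tile about its centre alters only the smaller rosettes. These moves carry any error to the south pole (Section~\ref{SecBasic}). There it is cancelled by an infinite network (Section~\ref{SecNet}), which is built into the tile and accumulates only on a null set (Section~\ref{SecReal}). The tile is assembled in Section~\ref{SecTil}.

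Several ideas are borrowed. The overall plan is the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{rrs}, with a cover-down step as in \cite{gklo}. The networks use Valiant's random routing \cite{va} and the commutator step of the Solovay--Kitaev algorithm \cite{dn}. Related constructions in abelian groups are the common tiles of several lattices by Kolountzakis \cite{ko}, the use of a finite group to merge tiling equations by Greenfeld and Tao \cite{gt}, and the Jordan measurable circle squaring by M\'ath\'e, Noel and Pikhurko \cite{mnp}.

\section{Basic Techniques}\label{SecBasic}

\subsection{Notations and Conventions}

\subsubsection*{Frames and axes}

We denote by $D(y,s)$ the open disc of centre $y$ and radius $s$ in the unit sphere, and by $|U|$ the area of a region $U$. A \textit{Jordan set} is a set whose boundary has area zero. Sets are identified with their indicator functions. Let $S$ be the south pole. A point $y$ has \textit{height} $\theta(y)=\operatorname{dist}(S,y)$ and \textit{level} $\zeta(y)=S\cdot y$.

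Elements of $G=SO(3)$ are also called \textit{frames}. We write $|g|$ for the angle of $g$, and use the bi-invariant metric $d(g,g')=|g^{-1}g'|$. The \textit{axis of a frame} $g$ is the point $n(g)=g^{-1}S$, so that $\zeta(gy)=n(g)\cdot y$. It should not be confused with the rotation axis of $g$. Let $H$ be the group of rotations about $S$, let $A=A_p$ be its subgroup of order $p$, and let $\Sigma=\Sp^2/A$. Elements of $H$ of finite order are called \textit{rational}. The positive constants $c,C$, and those implied by $O(\cdot)$, never depend on $p$ or on the small parameter $R$ introduced later.

\subsubsection*{Placements}

Fix an integer $m\ge10^4$ and a point $o$. Put $\eta=\pi/(m+1)$ and $V=D(o,\eta)$. Let $B_j$ be the group of rotations about $o$ of order $3^j$. The set of \textit{placements} is
\[
F=\bigcup_{j=0}^{m-1}h_jB_j\ \cup\ \bigcup_{k=1}^{m'}g_kB_m,\qquad r=\#F.
\]
The \textit{generators} $h_j,g_k\in G$ will be fixed in Proposition~\ref{FracProp}. We always require
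\[
|\theta(h_jo)-(j+1)\eta|<\eta/10 .
\]
The \textit{images} of a point or a frame $x$ are the $fx$, $f\in F$, taken modulo $A$. For a function $\chi$ on the sphere, let $g\chi=\chi\circ g^{-1}$ and
\[
\Phi(\chi)=\sum_{a\in A}\sum_{f\in F}af\chi .
\]
We regard $\Phi(\chi)$ as a function on $\Sigma$.

\subsubsection*{Layouts}

A \textit{layout} is a function with values in $\{0,1,2,\dots\}$, supported in $D(o,16\eta)$, and locally constant outside a compact null set. Equalities involving layouts are understood almost everywhere.

\begin{lem}\label{RedLem}
To prove the theorem, it suffices to find, for each $m$, a set $F$, a number $p$ and a layout $T$ with $\Phi(T)=1$.
\end{lem}

\begin{proof}
Such a layout takes only the values $0,1$. Replace it by the closure of the open set where it is locally equal to $1$. This is a Jordan set, and is the closure of its interior. Its $pr$ copies $afT$ have disjoint interiors. Their union is closed and of full measure, so it is the sphere.

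To make the tile connected, enclose it in a square of side $O(\eta)$ in a chart. Let $\Lambda$ be the union of $\partial T$ and the boundaries of the four quarters of every dyadic subsquare that meets $\partial T$. The latter boundaries form a connected null set whose closure is $\Lambda$. So $\Lambda$ is compact, connected and null, and it meets every component of $T$. Then $T\cup\Lambda$ is connected, has the same interior as $T$, and has diameter $O(\eta)$.
\end{proof}

\subsubsection*{Switches}

We write $[v]$ for the class of a frame $v$ modulo $A$ (or modulo $H$, when so stated), and form the formal sum $\im{x}=\sum_{f\in F}[fx]$. An identity $\sum\pm\im{x}=\sum\pm[v]$ implies
\[
\Phi\Big(\sum\pm x\chi\Big)=\sum\pm\sum_{a\in A}av\chi\qquad\text{for every function }\chi .
\]
A \textit{switch} is an ordered pair of frames $(x,x')$ with $x'\in B_mx$ and $xo\in D(o,6\eta)$. Its \textit{effect} is $\im{x'}-\im{x}$. The point of the definition of $F$ is that, for $b\in B_{j+1}$,
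\begin{equation}\label{SwitchEq}
\im{x}-\im{bx}=\sum_{i\le j}\ \sum_{b'\in B_i}\big([h_ib'x]-[h_ib'bx]\big).
\end{equation}

\subsection{Combinatorics}

Besides the Chernoff--Hoeffding bounds, we use three probabilistic tools.

\begin{lem}[Selection Lemma]\label{SelLem}
Let $Y_1,\dots,Y_n$ be independent random variables with finite ranges. Suppose that some pairs of values of distinct variables are declared to conflict, and that each value conflicts with an expected number at most $\frac18$ of the other variables. Then some outcome has no conflict.
\end{lem}

\begin{proof}
Let $\mathcal B_{ij}$ be the event that $Y_i,Y_j$ conflict. The events sharing a variable with $\mathcal B_{ij}$ have total probability at most $\frac14$. So the Lov\'asz local lemma \cite[Lemma 5.1.1]{as} applies with the weights $2\Pr(\mathcal B_{ij})$.
\end{proof}

The next lemma is Theorem 1.2 of Ehard, Glock and Joos \cite{egj}, with their parameter $\delta$ equal to $\frac12$.

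\begin{lem}\label{MatchLem}
Let $\epsilon=1/(100r^2)$ and let $\Delta$ be sufficiently large. Consider an $r$-uniform hypergraph with edge set $\mathcal E$, degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\epsilon^2})$ edges. Suppose we are given at most $\exp(\Delta^{\epsilon^2})$ non-negative weight functions $\omega$ on $\mathcal E$, each with $\omega(\mathcal E)\ge\Delta^{3/2}\max\omega$. Then there is a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\epsilon})\,\omega(\mathcal E)/\Delta$ for all of them.
\end{lem}

The last one follows from Theorem 2 of Boucheron, Bousquet, Lugosi and Massart \cite{bblm}.

\begin{lem}\label{MomLem}
Let $Z$ be a function of independent variables $Y_j$, and let $Z_j$ be its value after resampling $Y_j$. Put $\mathcal V=\E\big[\sum_j(Z-Z_j)^2\mid Y_1,Y_2,\dots\big]$. Then $\|Z-\E Z\|_q\le4\sqrt{q\|\mathcal V\|_{q/2}}$ for all $q\ge2$.
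\end{lem}

\subsection{Geometry}

\begin{lem}\label{SinLem}
Let $p\ge8$, $g\in G$ and $\xi\in\mathbb R^3$ with $\alpha=|\xi\times n(g)|>0$. Let $y$ be at distance at least $s$ from both poles. Then an interval of length $\alpha s/p^2$ contains $\xi\cdot g^{-1}ay$ for at most four $a\in A$.
\end{lem}

\begin{proof}
As a function of the angle of $a$, this is a constant plus a sinusoid of amplitude $\alpha\sin\theta(y)\ge2\alpha s/\pi$. On each monotone half period, three of the values spread over at least $1-\cos(4\pi/p)$ times the amplitude.
\end{proof}

The points $x_S=n(h_{14})$ and $x_N=-n(h_{m-15})$ are at distance about $15\eta$ from $o$, and each has a pole among its images. We call their $2r$ images the \textit{special points}.

\begin{lem}\label{GenLem}
Almost every choice of the generators has the following properties.
\begin{enumerate}[(i)]
\item Any three of the axes $n(f)$, $f\in FB_m$, are linearly independent, and no two are orthogonal.
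\item Let $x\in\{x_S,x_N\}$. Let $x'$ be $x_S$, $x_N$, or a point $\pm n(g)\in D(o,13\eta)$ with $g\in F$. Let $f,f'\in F$ and $(f,x)\neq(f',x')$. Unless $fx,f'x'$ are both poles, their distance in $\Sigma$ is at least $cp^{-3}$ for every $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The axes in (i) form $B_m$-orbits which can be moved independently, and three points of a small circle are linearly independent. So (i) asks for the non-vanishing of finitely many non-zero analytic functions.

In (ii) we may assume that $n(f)\cdot x=n(f')\cdot x'$ identically in the generators, as otherwise the levels differ almost surely. Suppose that $f,f'$ have different generators. Multiplying the generator of $f$ on the left by an element of $H$ changes the longitude of $fx$ and fixes $f'x'$. Now suppose that they have the same generator $h$. The points $x,x'$ are equal or come from different generators, so the identity forces $x=x'=\pm n(h)$, $f=hb$ and $f'=hb^{-1}$. Then the difference of longitudes varies with $\theta(ho)$. In both cases this difference is $2\pi\alpha$ for a non-constant analytic function $\alpha$. Almost surely $\operatorname{dist}(p\alpha,\mathbb Z)\ge cp^{-2}$ for all $p$.
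\end{proof}

From now on we assume (i) and (ii). By (i), for distinct $f,f'\in FB_m$ and any frame $v$,
\begin{equation}\label{MoveEq}
a\mapsto n(f'f^{-1}av)\ \text{ is injective on }H.
\end{equation}
A frame $v$ is \textit{low} if $\theta(vo)\le3\eta$.

\begin{lem}[Descent Lemma]\label{DescLem}
By adding the effects of switches, any term $\pm[v]$ can be turned into a signed sum of low frames, modulo $H$. The number of switches is bounded independently of $v$ and of the $g_k$. The identity can be made valid modulo a finite subgroup of $H$, and each switch can be chosen so that its images, other than the term it cancels, have axes not parallel to any previous axis.
\end{lem}

\begin{proof}
Suppose that $v$ is not low. Choose $j$ with $\rho=\theta(vo)-\theta(h_jo)\in[\eta/2,2\eta]$, and $a\in H$ such that $avo$ is on the meridian of $h_jo$. Let $x=h_j^{-1}av$ and let $b$ generate $B_{j+1}$. One term of \eqref{SwitchEq} is $[h_jx]=[av]$. Every other term $\pm[v']$ has $v'o$ at distance $\rho$ from some $h_io$ with $i\le j$, and $v'o\ne avo$. On these circles, $avo$ is the unique highest point. By compactness, $\theta(v'o)\le\theta(vo)-c$ with $c$ depending only on $m$, and this persists when $a$ is slightly changed.

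Use the switch $(x,bx)$ to cancel $+[v]$, or $(bx,x)$ to cancel $-[v]$, and repeat with the new terms. The process has bounded depth and bounded branching. Since $a$ may vary in an interval, it can be taken rational, and \eqref{MoveEq} lets the new axes avoid any finite set of lines.
\end{proof}

Let $\beta$ generate $B_1$, and let $\gamma=h_0\beta h_0^{-1}$. A \textit{path} from $v$ to $v'$ is a sequence
\[
v_0=v,\qquad v_i=\gamma a_iv_{i-1}\quad(1\le i\le\ell),\qquad v'=a_{\ell+1}v_\ell,
\]
with $a_i\in H$ close to $1$, such that $x_i=h_0^{-1}a_iv_{i-1}$ satisfies $x_io\in D(o,5\eta)$. By \eqref{SwitchEq}, the switch $(x_i,\beta x_i)$ has the effect $[v_i]-[v_{i-1}]$ modulo $H$. The \textit{axes of the path} are $n(v_i)$ for $0<i<\ell$, and $n(fx_i)$ for $f\in F\setminus\{h_0\}$.

\begin{lem}[Path Lemma]\label{PathLem}
Any two low frames $v,v'$ are joined by a path of bounded length. Its axes can be made pairwise non-parallel and to avoid any given finite set of lines. For every small $w\in G$, a change of the $a_i$ by $O(|w|)$ moves its end to $v'w$.
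\end{lem}

\begin{proof}
The map $(a_1,a_2,a_3)\mapsto\gamma a_3\gamma a_2\gamma a_1$ sends $(1,1,1)$ to $1$. Its partial derivatives there are the infinitesimal rotations about $S,\gamma^{-1}S,\gamma^{-2}S$, which are independent. So three steps lead from a low frame to any nearby frame. The low frames form a compact connected set, and the first claim follows. The same computation shows that any three consecutive $a_i$ move the end freely. This gives the last claim. It also shows that a small change of one $a_i$ can be compensated by any three consecutive others, with both ends fixed.

We may take $\ell\ge30$. Say that $n(fx_i)$ belongs to step $i$, and $n(v_i)$ to steps $i$ and $i+1$. Two axes with a common step are non-parallel by Lemma~\ref{GenLem}(i). An axis whose first step is $i$ is determined by $v,a_1,\dots,a_i$, and moves with $a_i$ by \eqref{MoveEq}. Likewise an axis whose last step is $i$ is determined by $v',a_{i+1},\dots,a_{\ell+1}$, and moves with $a_{i+1}$.

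Consider two axes with no common step. If the later one begins in the first two thirds of the path, move it and compensate at the end. If the earlier one ends in the last two thirds, move it and compensate at the beginning. Otherwise move the earlier one and compensate in the middle third. In each case the other axis stays fixed. In the same way any axis can be moved off the given lines. Being non-parallel is an open condition, so the coincidences can be removed one at a time.
\end{proof}

\begin{proposition}\label{FracProp}
The generators can be chosen, subject to Lemma~\ref{GenLem}, so that there is a Lipschitz function $\psi\ge0$, supported in $D(o,11\eta)$ and at least $c$ on $D(o,9\eta)$, with $\Phi(\psi)=p+O(1)$ uniformly on $\Sigma$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the average over $H$, and $\bar\Phi(\chi)=\sum_f\mathcal A(f\chi)$. By Riemann sums, it suffices to achieve $\bar\Phi(\psi)=1$. Fix the $h_j$ so that Lemma~\ref{GenLem} holds for every $m'$ and almost all $g_k$.

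By Lemmas~\ref{DescLem} and \ref{PathLem}, for any frames $v,v'$ there are boundedly many switches $(x,x')$ with total effect $[v]-[v']$ modulo $H$. They can be chosen measurably in $v'$ and independently of the $g_k$. Put $X_{v,v'}\chi=\sum(x'\chi-x\chi)$. Given a smooth $H$-invariant function $\xi$ of mean zero, use a fixed partition of unity to write $\xi=\sum v_i\chi_i$ with $\chi_i$ supported in $V$. Let
\[
\psi_\xi=\sum_i\int_GX_{v_i,v'}\chi_i\,dv'.
\]
As $\int_Gv'\chi_i\,dv'$ is the mean of $\chi_i$, we get $\bar\Phi(\psi_\xi)=\xi$. The function $\psi_\xi$ is Lipschitz, is supported in $D(o,7\eta)$, and satisfies $\|\psi_\xi\|_\infty\le C_0\|\xi\|_\infty$ with $C_0$ independent of the $g_k$.

Let $\psi_0\ge0$ be smooth, radial about $o$, supported in $D(o,11\eta)$ and equal to $1$ on $D(o,9\eta)$. Then $\mathcal A(f\psi_0)=\mathcal K(\zeta(fo),\cdot)$. By expansion in Legendre polynomials, $\mathcal K$ is smooth on $[-1,1]\times\Sp^2$, and $\int_{-1}^1\mathcal K(t,\cdot)\,dt$ is constant. Thus
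\[
3^{-m}\bar\Phi(\psi_0)=\int\mathcal K(t,\cdot)\,d\nu(t)+\sum_{k=1}^{m'}\mathcal K(t_k,\cdot),\qquad t_k=\zeta(g_ko),
\]
for a fixed finite measure $\nu$. With an arbitrarily small uniform error, replace $\nu$ by a measure $\nu'$ of the same mass with continuous density. For large $m'$, the measure $\frac12(m'+\|\nu'\|)\,dt-\nu'$ has mass $m'$ and density at least $m'/4$. Cut it into $m'$ intervals of mass $1$, and take their barycentres as the $t_k$. By Taylor's formula, the sum over $k$ differs from the integral against this measure by $O(1/m')$. Hence we can make $\bar\Phi(\psi_0)$ equal to a positive constant plus a function $\xi$ of mean zero with $\|\xi\|_\infty<1/(2C_0)$. This is an open condition on the $g_k$. A multiple of $\psi_0-\psi_\xi$ is the required function.
\end{proof}

We fix $F$ and $\psi$ for the rest of the paper.

\section{Networks}\label{SecNet}

A \textit{network} is a directed graph whose edges, the \textit{wires}, are labelled by elements of $G$, the \textit{twists}. Each vertex is a \textit{fork} (one wire in, two out), a \textit{merge} (two in, one out), a \textit{source} (one out) or a \textit{sink} (one in). A \textit{flow} assigns a Jordan set $Y$ to each wire. If the twist is $\tau$, the set enters the wire as $Y$ and leaves it as $\tau Y$. At every fork and merge, the set on the single wire must be the disjoint union of the sets on the other two, up to null sets.

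We describe an infinite network that carries a flow between almost arbitrary sets of equal area. Let $L$ be a large absolute constant, let $R$ be small, and put
\[
\rho_i=0.995^i\,R^6/1000,\qquad s_i=R^{200}L^{-i}\qquad(i\ge0).
\]
Let $X_1,X_2$ generate the rotations that move $o$ with unit speed along two orthogonal great circles.

Fix $i$, write $\rho=\rho_i$ and $s=s_i$, and choose $k$ with $20\rho\le2^ks/100<40\rho$. A \textit{station} is a fork joined to a merge by two wires with the twists $\exp(\pm2^jsX_\alpha/100)$. A \textit{track} is a series of $4k$ stations, in which $j$ runs through $0,\dots,k-1$ for each of $\alpha=1,2,1,2$ in turn. A \textit{bank} consists of $Lk$ parallel tracks, joined to one input wire by a tree of forks and to one output wire by a tree of merges. Twists not specified are $1$.

\textit{Stage} $i$ consists of two such banks $\mathcal B_i^+,\mathcal B_i^-$, including their input and output wires, and a merge followed by a fork. The outputs of $\mathcal B_i^+$ and $\mathcal B_{i+1}^-$ enter this merge, and the fork feeds $\mathcal B_{i+1}^+$ and $\mathcal B_i^-$. Finally, a fixed number of sources are merged into the input of $\mathcal B_0^+$, and the output of $\mathcal B_0^-$ forks to a fixed number of sinks. These parts belong to stage $0$. The wire at the $l$-th source or sink has the twist $\exp(10\,l\,uX_1)$, where $u=cR^6$ and $c$ is small in terms of the number of sources and sinks.

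We allow every twist of stage $i$ to be perturbed by at most $s_i^2$. Fix a point $z\in V$.

\begin{lem}[Routing Lemma]\label{RouteLem}
Let $(x_j)$ and $(y_j)$ be $s$-separated families of points of $D(z,2\rho)$, with the same index set. There are routes through a bank such that the $j$-th route takes $x_j$ to within $s/10$ of $y_j$, and points on the same track stay at least $3s$ apart all along the track.
\end{lem}

\begin{proof}
The perturbations add up to $o(s)$ along a route. So we may ignore them, and work with $s/20$ and $4s$ in place of $s/10$ and $3s$. Each half of a track offers the $4^k$ rotations $\exp(bX_2)\exp(aX_1)$, where $a,b$ are odd multiples of $s/100$ of size less than $2^ks/100$. For $x$ near $z$, the map $(a,b)\mapsto\exp(bX_2)\exp(aX_1)x$ is close to an isometry, and so is the corresponding map for the inverse rotations. Call a pair of halves valid for $j$ if it takes $x_j$ to within $s/20$ of $y_j$. Each half lies in $O(1)$ valid pairs, and each first half with $|a|,|b|\le\rho$ lies in at least one.

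For each $j$ independently, choose a track and a valid pair uniformly at random. The law of either half is then at most $C$ times the uniform law. At a given place in the first half, the point $j$ is at $gx_j$, with $g$ determined by the first half. At a place in the second half, it is within $s/20$ of $g^{-1}y_j$, with $g$ determined by the second half. For each fixed $g$, the points $gx_j$ are $s$-separated, and so are the points $g^{-1}y_j$. Hence, at a given place on a given track, the expected number of points in any disc of radius $4s$ is $O(1/(Lk))$. There are $O(k)$ places on a track, so Lemma~\ref{SelLem} applies when $L$ is large.
\end{proof}

Let $N(X,s)$ be the least number of discs of radius $s$ that cover $X$. A set $U$ is \textit{tame} if $N(\partial U,s)\le s^{-3/2}$ for all $s\le R^{200}$.

\begin{proposition}\label{FlowProp}
Suppose that tame subsets of $D(z,u)$ are given at the sources and at the sinks, with the same total area on both sides. If $R$ is small, they extend to a flow in which the wires of stage $i$ carry subsets of $D(z,1000\rho_i)$.
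\end{proposition}

\begin{proof}
Let $E_i^+$ be the set entering $\mathcal B_i^+$, and $E_i^-$ the set leaving $\mathcal B_i^-$. For a small absolute constant $\kappa$, we maintain
\begin{gather}
E_i^\pm\subset D(z,\rho_i),\qquad |E_i^+|=|E_i^-|\le\kappa\rho_i^2,\label{Inv1}\\
N(\partial E_i^\pm,s')\le\kappa^2\rho_i^2\,s_i^{-1/2}\,s'^{-3/2}\quad\text{for all }s'\le s_i.\label{Inv2}
\end{gather}
The twists at the sources and sinks make the given sets disjoint. This defines $E_0^\pm$, and both conditions hold for $i=0$.

Suppose they hold for $i$, and write $\rho=\rho_i$, $s=s_i$. Cut $E_i^\pm$ into pieces by the Voronoi cells of a maximal $s$-separated set. Each cell contains the disc of radius $s/2$ about its centre, and lies within $s$ of it. By \eqref{Inv2}, the cells meeting $\partial E_i^\pm$ have total area $O(\kappa^2\rho^2)\le\kappa\rho^2/10$. So there are $O(\kappa\rho^2/s^2)$ pieces. Pair off as many full cells of $E_i^+$ with full cells of $E_i^-$ as possible. Give each pair, and each remaining piece, its own \textit{slot} from a $10s$-separated subset of $D(z,\rho/2)$. There are enough slots because $\kappa$ is small.

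By Lemma~\ref{RouteLem}, route the pieces of $E_i^+$ through $\mathcal B_i^+$ from their cell centres to their slots. In $\mathcal B_i^-$, take routes from the slots to the cell centres, and send along each route the set that arrives as the corresponding piece of $E_i^-$. Pieces on a common wire are disjoint. On the tracks this follows from the lemma, and on the two trees from their being disjoint at the input and at the output.

Let $Y^+$ be the output of $\mathcal B_i^+$ and $Y^-$ the input of $\mathcal B_i^-$. Let $\tau$ be the twist of the wire from the merge to the fork of the stage. Send $Y^+\cup\tau^{-1}Y^-$ along this wire. The flow conditions then hold with
\[
E_{i+1}^+=\tau Y^+\setminus Y^-,\qquad E_{i+1}^-=\tau^{-1}Y^-\setminus Y^+.
\]
These sets lie in $D(z,\rho_{i+1})$, and both have area $|E_i^+|-|\tau Y^+\cap Y^-|$. If $|E_i^+|\ge\kappa\rho^2/2$, there are at least $0.4\kappa\rho^2/(\pi s^2)$ pairs. Each contributes a disc of radius $s/4$ to the intersection, so the area drops by at least $0.02\kappa\rho^2$. In either case \eqref{Inv1} holds for $i+1$. The new boundaries consist of rotated parts of the old boundaries and of the cell boundaries. So for $s'\le s$,
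\[
N(\partial E_{i+1}^\pm,s')\le C\rho^2s^{-1/2}s'^{-3/2}+C(\rho/s)^2(s/s')\le2C\rho^2s^{-1/2}s'^{-3/2}.
\]
This gives \eqref{Inv2} for $i+1$ when $L$ is large.
\end{proof}

\section{Geometric Realisation}\label{SecReal}

In this section we build the network out of switches. The result is an \textit{absorber}: a part of the tile which can be rearranged so as to vacate any tame subset of a small disc. Put $\mathsf N(s)=\exp\big(C(\log\log(1/s))^2\big)$, with $C$ sufficiently large.

\begin{proposition}\label{AbsProp}
Fix a frame $v$. For every sufficiently small $R_0$ there is $p_0$ with the following property. Let $R=R_0^{3^{t_0}}$ with $t_0$ large, and let $p\le1/R$ be a multiple of $p_0$. There are frames $x_i$ with $x_io\in D(o,7\eta)$ and with distinct images, and radii $\varrho_i\le R^6$ with $\sum\varrho_i^2\le\mathsf N(R)R^{12}$, such that $T_z=\sum_iD(x_iz,\varrho_i)$ is a layout for every $z\in V$, and the following hold.
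\begin{enumerate}[(a)]
\item For $s\le R^6$, there is a set $\Omega(s)$ of at most $\mathsf N(s)$ frames such that, modulo $A$, each image $fx_i$ either belongs to $\Omega(s)$ or is within $s-\varrho_i$ of it. The set $\Omega=\Omega(R^6)$ contains $v$, and its other members have axes at distance at least $c$ from $\pm n(v)$.
\item We have $\Phi(T_z)\le1$, unless $z$ is within $R^2$ of one of $\mathsf N(R)$ great circles or lies in a further set of area $R^{20}$.
\item For every tame $U\subset D(vz,u)$, there is a layout $T'$ with $\Phi(T')=\Phi(T_z)-\sum_{a\in A}aU$.
\end{enumerate}
\end{proposition}

The proof occupies the whole section.

\subsection{Tokens}

Choose a frame $x_0$ with $x_0o\in V$, whose images have axes not parallel to $n(v)$. Apply Lemma~\ref{DescLem}, with rational rotations and non-parallel axes, to $[v]$ and to the terms of $-\im{x_0}$. We get two finite families $I,J$ of switches with
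\begin{equation}\label{LeafEq}
[v]+\sum_I(\im{x'}-\im{x})=\sum\pm[l],\qquad
-\im{x_0}+\sum_J(\im{x'}-\im{x})=\sum\pm[l].
\end{equation}
The low frames $l$ on the right are the \textit{terminals}. The positive terminals will be the sources of the network, and the negative ones the sinks. Call $x_0$ and the first members of the switches the \textit{initial frames}. A negative term is created as an image of an initial frame, a positive term is not, and a cancellation pairs one term of each sign. Hence the images of the initial frames and the positive terminals have pairwise non-parallel axes.

Choose generic frames $v_*,x_*$ such that $v_*o$ and $h_0x_*o$ are within $\eta$ of $h_0o$. By Lemma~\ref{PathLem}, take the following paths:
\begin{itemize}
\item a loop from $v_*$ to $v_*$;
\item a path from $v_*$ to $h_0x_*$, and paths from $h_0\beta x_*$ and $h_0\beta^2x_*$ to $v_*$;
\item a path from each terminal to $v_*$.
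\end{itemize}
We arrange that all the axes met so far, including those of the images of $x_*$, are pairwise non-parallel. Let $\mathcal Y$ be this finite set of axes.

Identify the Lie algebra of $G$ with $\mathbb R^3$. Choose a plane $\Pi$ through $0$ such that no member of $\mathcal Y$ lies in $\Pi$ or is normal to it. Let $e_0$ be a unit normal, and let $e_1,e_2,e_3\in\Pi$ be unit vectors at mutual angles $2\pi/3$. A rotation is \textit{flat} if its rotation axis makes an angle at most $\kappa_0$ with $\Pi$ or with the normal line. For a small constant $\kappa_0$,
\begin{equation}\label{FlatEq}
\text{a flat rotation $g$ moves each point within $\kappa_0$ of $\mathcal Y$ by at least $\kappa_0|g|$.}
\end{equation}

Only finitely many rational rotations will be used. We let $A_0=A_{p_0}$ contain them all. The \textit{token graph} is a bipartite graph with two types of \textit{nodes}, the \textit{sites} $A_0v'\in A_0\backslash G$ and the \textit{tokens} $B_1x\in B_1\backslash G$. The token $B_1x$ is adjacent to the three sites $A_0h_0bx$, $b\in B_1$. The group $G$ acts on this graph from the right. The \textit{frame of a site} $A_0v'$ is $v'$. The \textit{frames of a token} $B_1x$ are the $fx$ with $f\in F\setminus\{h_0\}$, and they do not depend on the representative $x$. A family of nodes is \textit{$s$-separated} if the axes of all their frames are at mutual distances at least $s$.

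\subsection{Workshops}

Let $K\ge20$ be an absolute constant, fixed in Section~\ref{SecAbs}. Let $\epsilon_0$ be small in terms of $K$ and $\kappa_0$. In this subsection $R$ is any sufficiently small number, and $\lambda=R^{1.1}$.

For a set $P$ of nodes, call $w\in G$ a \textit{letter} if some node of $P$ is adjacent to some node of $Pw$. The inverse of a letter is a letter. A \textit{workshop of size $R$} is a finite connected $10R$-separated set $P$ of nodes, with axes within $\kappa_0$ of $\mathcal Y$, such that:
\begin{enumerate}[(W1)]
\item for each $h\in G$ with $R^3\le|h|\le R$, there is a letter within $\epsilon_0|h|$ of $h$;
\item $P$ contains two tripods, one centred at a site and the other at a token. In each, the end of the $\alpha$-th leg is adjacent to a node of $Pw_\alpha$, for some $w_\alpha$ within $\epsilon_0\lambda$ of $\exp(\lambda e_\alpha)$.
\end{enumerate}
A node is \textit{docked at position $i$} if it is adjacent to a node of $P\tau_i$, for some $\tau_i$ within $\epsilon_0\lambda$ of $\exp(10i\lambda e_1)$.

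\begin{lem}\label{FirstLem}
For small $R_0$ and suitable $p_0$, there is a workshop $P_0$ of size $R_0$, and the $i$-th terminal is joined in the token graph to a node docked at position $i$. All frames are within $o(1)$, as $R_0\to0$, of the corresponding frames of the paths chosen above.
\end{lem}

\begin{proof}
Perturb the loop to one with rational rotations that ends at $v_*g$, where $g$ is within $R_0$ of $\exp(\sqrt{R_0}\,e_1)$. Its right translates by $g^j$, $0\le j\le C\log(1/R_0)$, form a string of nodes through the sites $A_0v_*g^j$. To each of these sites attach a translate of the token $B_1x_*$ with its three paths. Perturb the two returning paths to end at $v_*g^jw$ and $v_*g^jw'$, where $w,w'$ are any prescribed elements of size at most $R_0$, and omit these two ends. By an arbitrarily small further change, all rotations become rational.

The result is a tree $P_0$ with branch nodes of both types, whose free ends supply $C\log(1/R_0)$ letters of our choice, to any accuracy. This gives (W1) and (W2). By \eqref{FlatEq} it is $c\sqrt{R_0}$-separated. Finally, perturb the path from the $i$-th terminal to a rational one ending close to $v_*\exp(10iR_0^{1.1}e_1)$, and omit its end.
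\end{proof}

Fix a workshop $P$ of size $R$. A \textit{walk} is a sequence $g_0,\dots,g_n\in G$ in which each $g_{j+1}g_j^{-1}$ is a letter. Thus $Pg_j$ is adjacent to $Pg_{j+1}$. Walks can be reversed, and translated on the right. We call $g'g^{-1}$ the \textit{difference} of $g$ and $g'$. Real powers of small rotations are taken in their one-parameter subgroups.

\begin{lem}\label{BridgeLem}
Let $\lambda/2\le|g|\le3\lambda$, and let $g$ be within $10\epsilon_0\lambda$ of $\exp\Pi$. There is a walk of length $O(\log(1/R))$ from $1$ to a point within $R^K$ of $g$, such that:
\begin{enumerate}[(i)]
\item its inner points are within $|g|/100$ of $g^{1/2}$;
\item all its points are within $O(\epsilon_0\lambda)$ of $\exp\Pi$;
\item any two of its points are at least $c\lambda$ apart, or have a flat difference of angle at least $R^{2.6}$.
\end{enumerate}
The constants depend only on $K$.
\end{lem}

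We call such a walk a \textit{bridge}.

\begin{proof}
We prove by induction on $k\le K$ that there is a bridge with error $R^{2.5+k}$, for every $g$ of size comparable to $\lambda$ and within $O(\epsilon_0\lambda)$ of $\exp\Pi$. The recursion has bounded depth, so all constants depend only on $K$.

Take a letter $w$ within $\epsilon_0|g|$ of $g^{0.499}$. Then $h=w^{-1}gw^{-1}$ is within $2\epsilon_0|g|$ of $g^{0.002}$. It suffices to find a walk from $1$ to within $R^{2.5+k}$ of $h$, which stays within $2|h|$ of $1$ and satisfies (ii) and (iii). Indeed, we then add one step $w$ before it and one after it.

For $k=0$, aim the $j$-th step at $h^{1-2^{-j}}$. By (W1) we land within $2\epsilon_02^{-j}|h|$ of this point. Stop as soon as the distance to $h$ is at most $R^{2.5}$. Every difference has angle at least $R^{2.5}/4$, and rotation axis within $O(\epsilon_0)$ of that of $h$. So it is flat.

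To pass from $k$ to $k+1$, put $a=|h|/10$. Take a bridge with error $R^{2.5}$ from $1$ towards $\exp(-a^2e_0)h$, and let $h'$ be its end. Since $R^{2.5}=o(a^2)$, the rotation $hh'^{-1}$ has angle $(1+o(1))a^2$ and rotation axis close to $e_0$. The commutator of the rotations by a small angle $a'$ about two perpendicular axes has angle $(1+o(1))a'^2$, and its rotation axis is nearly perpendicular to both. By continuity in $a'$ and conjugation, we can therefore write
\[
hh'^{-1}=w_2^{-1}w_1^{-1}w_2w_1,
\]
where $w_1,w_2$ have angle $(1+o(1))a$ and perpendicular rotation axes within $o(1)$ of $\Pi$. Replace $w_1,w_2$ by the ends of bridges with error $R^{2.5+k}$. The commutator is trivial when either argument is $1$, so its derivatives are $O(a)$. Hence it changes by $O(aR^{2.5+k})\le R^{3.5+k}$.

Starting from $h'$, follow these two bridges and then their reverses. The five ends lie at the corners of an approximate square of side $a$. The first and last of them have a difference of angle about $a^2$ with rotation axis close to $e_0$, which is flat. The inner points of the four bridges lie near the midpoints of the four sides. Those of the first bridge are at distance at least $3a$ from the square. This gives (ii) and (iii).
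\end{proof}

We next draw graphs in the token graph. Let $\Gamma$ be a graph with degrees at most $3$, in which each vertex of degree $3$ is marked as a site or a token. Each edge is oriented and has a label $\tau$ with $|\tau|\le2R^3$. We are given a subtree $\Gamma_*$ whose labels are $1$. We are also given boundedly many vertices of degree $1$ outside $\Gamma_*$, the \textit{anchors}, and for the $i$-th anchor a node docked at position $i$.

A \textit{drawing} of $\Gamma$ represents each vertex by a node, of the marked type if there is a mark, and each anchor by its given node. It represents each edge by a sequence of nodes between its ends. Consecutive nodes are adjacent, except that each edge outside $\Gamma_*$ has one \textit{jump}. This is a consecutive pair $\nu,\nu'$ such that $\nu$ is adjacent to $\nu'\tau'$ for some $\tau'$ within $R^K$ of the label.

\begin{lem}[Drawing Lemma]\label{DrawLem}
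If $\Gamma$ has at most $(\log(1/R))^4$ edges, then it has a drawing whose nodes, apart from the anchors, are $10R^3$-separated and lie in $PQ$. Here $Q$ is a set of at most $(\log(1/R))^{C}$ rotations of angle at most $R$.
\end{lem}

\begin{proof}
Subdivide each edge into at least three segments, and lay out the result in $\Pi$, with crossings allowed, as follows. The segments are straight, with lengths between $1$ and $2$. Their ends and midpoints form a $\frac1{10}$-separated set. The $i$-th anchor is at $10ie_1$, and the segments at a vertex of degree $3$ are the vectors $e_1,e_2,e_3$. This can be done within distance $(\log(1/R))^C$ of $0$, by spacing out the vertices on a line and giving each edge its own horizontal and vertical lanes.

On each edge outside $\Gamma_*$, reserve a middle segment for the jump. The other segments form a forest, with at most one anchor in each tree. We assign to every end $q$ of a segment an element $g_q$ within $3\epsilon_0\lambda$ of $\exp(\lambda q)$. In each tree, start with $\tau_i$ at its anchor, or with $\exp(\lambda q)$ at any point if it has no anchor, and proceed along the tree. For a segment at a vertex $q$ of degree $3$, impose $g_{q+e_\alpha}=w_\alpha g_q$, using the tripod of the marked type. For any other segment, leading to $q'$, follow a bridge aimed at $\exp(\lambda q')$, and let $g_{q'}$ be its end. Lastly, for a jump segment from $q$ to $q'$ with label $\tau$, follow a bridge from $g_q$ aimed at $g_{q'}\tau$. It ends at some $g_{q'}\tau'$ with $d(\tau',\tau)\le R^K$. Let $Q$ consist of the $g_q$ and the inner points of all the bridges.

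All points of $Q$ are within $O(\epsilon_0\lambda)$ of $\exp\Pi$. So two of them at distance at least $c\lambda$ have a flat difference, as $\epsilon_0$ is small. By Lemma~\ref{BridgeLem}, all differences in $Q$ are therefore flat, with angle at least $R^{2.6}$. The axis of a frame $\omega g$ is $g^{-1}n(\omega)$. For different frames $\omega$ of $P$, these axes are at least $8R$ apart. For the same $\omega$ and different $g\in Q$, they are at least $\kappa_0R^{2.6}$ apart by \eqref{FlatEq}. So the sets $Pg$, $g\in Q$, are disjoint, and their union is $10R^3$-separated. Each is connected, and consecutive ones are adjacent. Inside them, take the tripods at the vertices of degree $3$, and simple paths elsewhere.
\end{proof}

\subsection{Absorbers}\label{SecAbs}

\begin{proof}[Proof of Proposition~\ref{AbsProp}]
Put $R_t=R_0^{3^t}$, $\lambda_t=R_t^{1.1}$ and $R=R_{t_0}$. Take the network of Section~\ref{SecNet}, with the terminals as its sources and sinks. Assign stage $i$ to the \textit{step} $t\ge t_0$ for which $R_{t+1}^6<1000\rho_i\le R_t^6$. Then $0.995^i>R_t^{18}$, and so $s_i^2\ge R_t^K$ for an absolute constant $K$. This fixes $K$. The stages of step $t$ have $O((\log(1/R_t))^3)$ wires in all.

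\medskip\noindent\textit{Drawing the network.}
We start from Lemma~\ref{FirstLem}. At step $t=0,1,2,\dots$ we have a workshop $P_t$ of size $R_t$, and some unfinished wires ending at docked nodes. For $t\le t_0$ these are the wires at the terminals. For $t>t_0$ they are the two wires between the last stage drawn and the next one. We apply Lemma~\ref{DrawLem} to the graph with the following parts.
\begin{itemize}
\item The stages of step $t$, with the forks marked as tokens, the merges marked as sites, and the twists as labels. An unfinished wire is continued from its anchor.
\item A tree $\Gamma_*$ with $O(\log(1/R_t))$ leaves, and extra edges joining its leaves in disjoint pairs. Their labels include a point within $\epsilon_0|h|/2$ of each $h$ with $R_{t+1}^3\le|h|\le R_{t+1}$. For each of the two marks, $\Gamma_*$ has a vertex whose three branches lead to edges labelled $\exp(\lambda_{t+1}e_\alpha)$, $\alpha=1,2,3$.
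\item For the $i$-th wire that remains unfinished, an edge from its drawn end to a further leaf of $\Gamma_*$, labelled $\exp(10i\lambda_{t+1}e_1)$. Only the part before the jump is added to the wire.
\end{itemize}
The drawn nodes that are not part of the network form a workshop $P_{t+1}$ of size $R_{t+1}$, at which the unfinished wires are docked. All axes stay close to $\mathcal Y$, because $\sum R_t$ is small.

In the limit, the whole network is drawn. Each wire has exactly one jump, and we take its $\tau'$ as the actual twist. By the choice of $K$, this is an allowed perturbation. The number of nodes drawn up to step $t$ is $\exp(O(t^2))$, since step $t$ multiplies it by at most $(\log(1/R_t))^C$. Every frame drawn at step $t$ or later is within $2R_t$ of a frame of $P_t$.

\medskip\noindent\textit{The discs.}
Each token $\nu'$ of the drawn network has exactly one predecessor. This is a site $\nu$ adjacent to $\nu'\tau$, where $\tau=1$ except at a jump. Choose the representative $x$ of $\nu'$ with $A_0h_0x\tau=\nu$. Give it the radius $R_t^6$, where $t$ is the step assigned to the wire by which the token is entered. The frames $x_i$ are these representatives, together with the initial frames, which get the radius $R^6$.

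The images of $x$ are the frames of $\nu'$ and, up to the twist, the frame of $\nu$. Each site has at most one successor, and a negative terminal has none. So no frame is used twice. For $R_{t+1}<s\le R_t$, let $\Omega(s)$ consist of the images that arise up to step $t+1$ and the frames of $P_{t+2}$. This proves (a) and the bound on $\sum\varrho_i^2$. It also shows that the discs accumulate only on a compact null set, so $T_z$ is a layout.

\medskip\noindent\textit{Proof of (b).}
Let $\omega$ be an image that arises at step $t\ge t_0$, where everything earlier is counted in step $t_0$. Its disc has radius at most $R_t^6$. Let $\omega'$ be another image of step $t$ or $t+1$, or a frame of $P_{t+2}$. By the separation in Lemma~\ref{DrawLem}, $|n(\omega)-n(\omega')|\ge R_t^3$. Hence the levels $n(\omega)\cdot z$ and $n(\omega')\cdot z$ differ by more than $3R_t^6$, unless $z$ is within $O(R_t^3)$ of a certain great circle. Outside one more such strip, $\omega z$ is at distance at least $R_t^3$ from the poles, and then its disc embeds in $\Sigma$. The discs of later steps are within $R_t^6$ of the points $\omega'z$ given by $P_{t+2}$. So outside all these strips, the discs are embedded and disjoint in $\Sigma$. There are $\exp(O(t^2))$ strips for each $t$, and those with $t\ge t_0+2$ have total area less than $R^{20}$.

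\medskip\noindent\textit{Proof of (c).}
Let $U_I=v^{-1}U$, and let $U_J$ be the disc about $z$ of area $|U|/r$. Add to $T_z$ the function
\[
\sum_I(x'U_I-xU_I)-x_0U_J+\sum_J(x'U_J-xU_J).
\]
By \eqref{LeafEq}, this subtracts $\sum_aaU$ from $\Phi(T_z)$. It also creates a surplus $lU_I$ or $lU_J$ at each positive terminal $l$, and a deficit of the same form at each negative one. The signs in the two identities \eqref{LeafEq} add up to $1$ and $-r$, so the surplus and the deficit have equal area. Extend the sets $U_I,U_J$ at the terminals to a flow by Proposition~\ref{FlowProp}.

Consider a token with representative $x$, and let $Y$ be the set flowing through it. Then $xY$ lies in the disc of $x$. For each part $Y'$ of $Y$ that leaves towards the site $A_0h_0bx$, replace $xY'$ by $bxY'$. By \eqref{SwitchEq}, this changes $\Phi$ only by removing $Y$ at the preceding site and adding its parts at the following sites, in accordance with the twists. These changes are absolutely summable in $L^1$. They cancel at every site other than the terminals, where they remove the surplus and the deficit. The resulting function $T'$ is non-negative. It is a layout, because each disc is cut into at most three Jordan sets, and the discs and their $B_1$-rotations accumulate on a compact null set.
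\end{proof}

\section{Tilings}\label{SecTil}

Choose finitely many frames $v_k$ such that the discs $D(v_ko,\eta/2)$ cover a meridian. Apply Proposition~\ref{AbsProp} to all of them, with common $R_0$, $p_0$ and $u=cR^6$. We let $t_0\to\infty$, and choose a multiple $p$ of $p_0$ with $\log p\sim(\log(1/R))^{1/3}$. Then
\[
p=R^{-o(1)},\qquad \mathsf N(R^C)=p^{o(1)}.
\]
Put $\sigma=p^{-1/(1000r^2)}$ and $\delta=\sigma^{3/2}$. We will scatter absorbers with density about $\sigma$, cover all but a proportion $O(\delta)$ of the rest, and pass what remains to the absorbers.

\subsection{Poles and Stars}

Let $T^{\rm pole}$ be the union of two sectors of radius $R$ and angle $2\pi/p$, with apexes $x_S$ and $x_N$. By Lemma~\ref{GenLem}(ii), $\Phi(T^{\rm pole})$ is a set $Z_0\subset\Sigma$. It contains the discs of radius $R$ about both poles, and lies within $R$ of the special points.

Let $\Sigma'$ be the set of points of $\Sigma$ at distance at least $R/2$ from the poles. The \textit{star} of $y\in\Sigma'$ is the family of points $x=f^{-1}ay\in D(o,12\eta)$, indexed by $f\in F$ and $a\in A$. The other $r-1$ images of $x$ are its \textit{partners}. By Proposition~\ref{FracProp}, at least $cp$ members of each star lie in $D(o,11\eta)$. By Lemmas~\ref{SinLem} and \ref{GenLem}(i),
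\begin{equation}\label{CodegEq}
\text{a disc of radius $R^2$ contains partners of only $O(1)$ members of a star.}
\end{equation}
A member $x$ is \textit{regular} if its partners are at distance at least $R^{1/4}$ from the special points and from the equator, and the values of $|\zeta|$ at its $r$ images differ pairwise by at least $R^2$.

\begin{lem}\label{RegLem}
All but $O(1)$ members of each star are regular.
\end{lem}

\begin{proof}
For the second condition, apply Lemma~\ref{SinLem} to the vectors $n(f')\pm n(f'')$, which are not parallel to $n(f)$. The first condition also follows from Lemma~\ref{SinLem} if $y$ is at distance at least $R^{1/8}$ from the poles. Otherwise $x$ is within $R^{1/8}$ of $\pm n(f)$, and it follows from Lemma~\ref{GenLem}.
\end{proof}

\subsection{Random Choices}

\subsubsection*{Absorbers}

Call a pair $(v_k,z)$, $z\in V$, \textit{good} if $\Phi(T_z)\le1$ and all the points $\omega z$, $\omega\in\Omega$, are at distance at least $2R$ from the special points in $\Sigma$. The good pairs have proportion $1-o(1)$. Choose $M=\lceil\sigma/(pu^2)\rceil$ good pairs independently and uniformly, and call them the absorbers. The $j$-th absorber has a layout $T_j=T_z$, a \textit{footprint} $Z_j=\Phi(T_j)$, and a \textit{root} $D(v_kz,u)$.

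A point of $\Sigma$ is \textit{near} an absorber if it is within $10R^6$ of some $\omega z$, $\omega\in\Omega$. Two absorbers \textit{collide} if some point is near both. We call a point
\begin{itemize}
\item \textit{rooted} if it is within $u/2$ of the centre of a root,
\item \textit{spoiled} if it is near an absorber that collides with another one,
\item \textit{marginal} if it is within $3R^{20}$ of the boundary of a footprint.
\end{itemize}
For one absorber and one frame $\omega$, the point $\omega z$ is within $s$ of a given point of $\Sigma$ with probability $O(ps^2)$. So a given point is near some absorber with probability at most $\sigma p^{o(1)}$, and the same bound holds for a given absorber to collide with another. By Proposition~\ref{AbsProp}(a) with $s=R^{20}$, a given point is marginal with probability less than $R^5$.

Let $\psi_1=\E\sum_jT_j$ and $\varphi=\Phi(\psi_1)$. Then $\psi_1\le\sigma p^{-1+o(1)}$ is supported in $D(o,9\eta)$, and $\varphi(y)\le\sigma p^{o(1)}$ is the expected number of footprints containing $y$. Define
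\[
\mu(x)=\frac{\psi(x)/p-\psi_1(x)}{\prod_{f\in F}(1-\varphi(fx))}.
\]
By Proposition~\ref{FracProp}, we have $0\le\mu\le C/p$ and
\begin{equation}\label{WeightEq}
\sum_{x\text{ in the star of }y}\mu(x)\prod_{\text{partners }y'}(1-\varphi(y'))=\frac{\Phi(\psi)(y)/p-\varphi(y)}{1-\varphi(y)}=1+O(1/p).
\end{equation}

\subsubsection*{Coins}

Independently of the absorbers, we pack $\Sigma$ with disjoint discs, the \textit{coins}, of radii $b_k=\delta^kR^{20}$. At round $k=1,2,\dots$, take a Poisson process of intensity $b_k^{-2}$. Keep the disc of radius $b_k$ about one of its points if no other point of the process is within $2b_k$, and the disc misses all earlier coins. On $\Sigma'$ this construction is invariant under local isometries, and has range of dependence $O(R^{20})$.

Let $\pi_k$ be the probability that a point of $\Sigma'$ is uncovered after round $k$. The probability that it is outside the earlier coins but within $b_k$ of one of them is at most $3\delta$. Hence $\pi_{k-1}-\pi_k\ge c(\pi_{k-1}-3\delta)$. We stop as soon as $\pi_k\le4\delta$. There are $O(\log(1/\delta))$ rounds, so $\delta b_k\ge R^{21}$ throughout, and each round covers a proportion at least $c\delta$.

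The \textit{core} of a coin of radius $b_k$ is the concentric disc of radius $\delta b_k$. A point lies in such a core with a probability $\alpha_k\ge c\delta^3$. A coin is \textit{usable} if it misses $Z_0$ and all the footprints. A point is \textit{lost} if it is spoiled, or marginal, or there is no coin of any radius $b_k$ whose centre is within $(1-3\delta)b_k$ of it. The last event has probability $O(\delta)$.

\begin{lem}\label{ProbLem}
Let $x$ be a regular member of a star, with partners $y_1,\dots,y_{r-1}$.
\begin{enumerate}[(i)]
\item With probability $\prod(1-\varphi(y_i))+O(\delta)$, no partner lies in a footprint.
\item With probability at least $c\sigma^{r-1}$, all partners are rooted and none is spoiled.
\item The probability that $y_2,\dots,y_{r-1}$ lie in roots is $O(\sigma^{r-2})$. The probability that in addition $y_1$ is lost is $O(\delta\sigma^{r-2})$.
\end{enumerate}
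\end{lem}

\begin{proof}
Let $\mathcal X$ be the event that two different partners are near the same absorber, or near two colliding absorbers. We first show that $\Pr(\mathcal X)\le p^{-1+o(1)}$, which is $o(\sigma^{r+1})$. If $\omega z$ is within $10R^6$ of $ay_i$, then $\omega'z$ has level $n(g)\cdot ay_i+O(R^6)$, where $g=\omega'\omega^{-1}$. If $|n(g)\times S|\le R^2/10$, this level is within $R^2/4$ of $\pm\zeta(y_i)$. Otherwise, by Lemma~\ref{SinLem}, it is within $O(R^6)$ of a given number for at most four $a\in A$. As the values $|\zeta(y_i)|$ are $R^2$ apart, each way for $\mathcal X$ to occur confines one of the rotations $a$ to four values out of $p$. The union bound over absorbers and frames gives the claim.

Outside $\mathcal X$, different partners are served by different absorbers. So (i) follows from inclusion--exclusion, with an error $\sigma^2p^{o(1)}+p^{-1+o(1)}=O(\delta)$. The first part of (iii) follows from the union bound over $r-2$ distinct absorbers. Outside $\mathcal X$, spoiling $y_1$ requires two further absorbers, which costs a factor $\sigma^2p^{o(1)}\le\delta$. Being marginal has negligible probability, and the coins are independent of the absorbers. This proves (iii).

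For (ii), we show that one absorber makes $y_i$ rooted with probability at least $cpu^2$. For a suitable $k$, at least $cp$ of the disjoint discs $D(v_k^{-1}ay_i,u/2)$, $a\in A$, lie in $V$. We must check that they consist mostly of good points $z$. Consider a strip $|\xi\cdot z|\le R^2$ from Proposition~\ref{AbsProp}(b), where $|\xi|=1$. If $|\xi\times n(v_k)|\le R^{1/2}$, it meets none of the discs, because $y_i$ is $R^{1/4}$ away from the equator. Otherwise it meets at most four, by Lemma~\ref{SinLem}. The condition on the special points holds for $\omega=v_k$ by regularity. For any other $\omega\in\Omega$ it affects $O(1)$ discs, by Proposition~\ref{AbsProp}(a) and Lemma~\ref{SinLem}. So only $p^{o(1)}$ discs and a set of area $R^{20}$ are excluded.

Now split the absorbers into $r-1$ nearly equal groups, one for each partner. All partners are rooted with probability at least $c\sigma^{r-1}$. Outside $\mathcal X$, spoiling one of them as well requires a further absorber, so it has probability at most $\sigma^rp^{o(1)}$.
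\end{proof}

An \textit{option} for $y\in\Sigma'$ is a regular member $x\in D(o,11\eta)$ of its star, all of whose partners are rooted and not spoiled. A \textit{link} of $y$ is a pair $(x,y')$, where $x$ is a regular member of its star, $y'$ is a partner, and all the other partners lie in roots.

\begin{lem}\label{ConcLem}
The absorbers and the coins can be chosen so that every $y\in\Sigma'$ outside a set of area $R^{100}$ has the following properties.
\begin{enumerate}[(i)]
\item For each $k$, the sum of $\mu(x)$ over the regular members of its star, all of whose partners lie in cores of usable coins of radius $b_k$, is $(1+O(\delta))\alpha_k^{r-1}$.
\item It has at least $cp\sigma^{r-1}$ options.
\item It has $O(p\sigma^{r-2})$ links, and $y'$ is lost for only $O(p\delta\sigma^{r-2})$ of them.
\end{enumerate}
\end{lem}

\begin{proof}
For a partner in a core, the coin is unusable if the partner lies in a footprint. It is usable if the partner is neither in a footprint nor marginal. So we may replace the sum in (i) by the two sums given by these conditions, between which it lies. After multiplying them by $p$, each quantity in the lemma is a sum $Z$ of $O(p)$ bounded terms. By Lemmas~\ref{RegLem}, \ref{ProbLem} and \eqref{WeightEq}, the expectations are as stated. An error of $p^{2/3}$ is harmless. By Fubini's theorem and Markov's inequality, it suffices to prove that $|Z-\E Z|\le p^{2/3}$ with probability at least $1-R^{200}$, for each fixed $y$.

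Condition on the absorbers. By \eqref{CodegEq}, the terms split into $O(1)$ families of independent variables. By Hoeffding's inequality, $Z$ is within $p^{0.6}$ of its conditional expectation $Z'$, except with probability $\exp(-p^{c})$.

To $Z'$ we apply Lemma~\ref{MomLem} with $q=(\log p)^4$. Let $W$ be one more than the largest number of absorbers near a single point. Binomial tail bounds on an $R^6$-net give $\|W\|_{2q}=p^{o(1)}$. An absorber collides with at most $p^{o(1)}W$ others. So resampling one absorber affects only the points in $p^{o(1)}W$ discs of radius $10R^6$. By \eqref{CodegEq}, it changes $Z'$ by at most $p^{o(1)}W$. There is no change at all unless the old or the new absorber is near one of the $O(p)$ partners, or collides with an absorber that is. This holds for at most $p^{1+o(1)}W^2$ old absorbers, and in expectation for at most $p^{1+o(1)}W$ new ones. Hence $\mathcal V\le p^{1+o(1)}W^4$ and $\|Z'-\E Z'\|_q\le p^{1/2+o(1)}$. A deviation of $p^{0.6}$ therefore has probability at most $e^{-q}$, which is smaller than every fixed power of $R$.
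\end{proof}

\subsection{Construction}

Fix the absorbers and the coins as in Lemma~\ref{ConcLem}. Let $\mathcal N$ be a maximal $R^{30}$-separated set of points $y$ with the properties listed there. Every point of $\Sigma$ at distance at least $R$ from the poles is within $2R^{30}$ of $\mathcal N$.

\begin{proposition}\label{BulkProp}
There is a finite union of discs $T^{\rm bulk}\subset D(o,12\eta)$ whose images lie in distinct usable coins. In each of these coins, of radius $b_k$ say, the image contains the concentric disc of radius $(1-2\delta)b_k$. For each $y\in\mathcal N$, only $O(p\delta\sigma^{r-2})$ links $(x,y')$ have $y'$ in a usable coin that is not filled in this way.
\end{proposition}

\begin{proof}
For a set $e$ of $r$ usable coins of the same radius $b_k$, let $X(e)$ be the set of points $x$ that have one image in each of their cores. Put
\[
t(e)=\frac{1}{\alpha_k^{r-1}\,|D(o,\delta b_k)|}\int_{X(e)}\mu(x)\,dx.
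\]
The sum of $t(e)$ over the sets containing a given coin is an average, over the points $y$ of its core, of sums over the star of $y$. The images of a regular member lie in distinct coins. The irregular members and the exceptional points $y$ contribute $o(\delta)$. So by Lemma~\ref{ConcLem}(i), this sum is $1+O(\delta)$. By \eqref{CodegEq}, the sum over the sets containing two given coins is $O(\delta^{-3r}/p)\le p^{-0.9}$.

Keep each $e$ independently with probability $\sqrt p\,t(e)$. There are at most $R^{-43}=\exp(O((\log p)^3))$ usable coins. By Chernoff's bound, we get a hypergraph on them with all degrees $(1+O(\delta))\sqrt p$ and all codegrees at most $p^{1/4}$.

For $y\in\mathcal N$, let the weight of a usable coin be the number of links $(x,y')$ of $y$ with $y'$ in that coin. This is $O(1)$ by \eqref{CodegEq}. Let the weight of an edge be the total weight of its coins. We may ignore those $y$ for which all the coins together weigh less than $\sqrt p$. For the others, apply Lemma~\ref{MatchLem} with $\Delta=(1+C\delta)\sqrt p$. Since $\Delta^{-\epsilon}\le\sigma^5$, the matching misses only a proportion $O(\delta)$ of each weight. Lemma~\ref{ConcLem}(iii) gives the stated bound. For each edge $e$ of the matching, choose $x\in X(e)$ with $\mu(x)>0$, and include $D(x,(1-\delta)b_k)$ in $T^{\rm bulk}$.
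\end{proof}

\begin{proof}[Proof of the Theorem]
Let $\mathcal J$ be the set of absorbers that collide with no other. The sets $Z_0$, $\Phi(T^{\rm bulk})$ and $Z_j$, $j\in\mathcal J$, are disjoint. Let $E$ be the complement of their union in $\Sigma$.

Consider a link $(x,y')$ such that $y'$ is not lost. If $y'$ lies in a footprint, then it is at depth more than $3R^{20}$ in some $Z_j$, $j\in\mathcal J$. Otherwise it lies in a usable coin, and if this coin is filled then $y'$ is at depth at least $R^{21}$ in $\Phi(T^{\rm bulk})$. By Lemma~\ref{ConcLem}(iii) and Proposition~\ref{BulkProp}, we conclude that
\begin{equation}\label{LoadEq}
\text{each $y\in\mathcal N$ has $O(p\delta\sigma^{r-2})$ links $(x,y')$ with $y'$ within $8R^{30}$ of $E$.}
\end{equation}

Cut $E$ into pieces $E_y$ by the Voronoi cells of the points $y\in\mathcal N$. For each non-empty piece, choose an option for $y$ uniformly and independently. Say that two options conflict if a partner of one is within $4R^{30}$ of a partner of the other.

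Fix a partner $y_*$ of some option, and a point $y_0\in\mathcal N$ within $2R^{30}$ of it. Suppose that an option $x$ for $y$, where $E_y\neq\emptyset$, has a partner within $4R^{30}$ of $y_*$. Then $x$ is within $6R^{30}$ of a member $x'$ of the star of $y_0$. One partner $y'$ of $x'$ is within $6R^{30}$ of $y$, and hence within $8R^{30}$ of $E$. The other partners of $x'$ lie in roots. Each pair $(x',y')$ arises in this way from $O(1)$ options. By \eqref{LoadEq} and Lemma~\ref{RegLem}, there are $O(p\delta\sigma^{r-2})$ such options in all. By Lemma~\ref{ConcLem}(ii), each is chosen with probability $O(1/(p\sigma^{r-1}))$. So the expected number of conflicts with a fixed option is $O(\delta/\sigma)=o(1)$. By Lemma~\ref{SelLem}, we can choose the options without conflicts.

For the option $x=f^{-1}ay$ chosen for $y$, take the set $f^{-1}aE_y$, with $E_y$ lifted to the sphere near $y$. Let $T^{\rm rest}$ be the sum of these sets. One image of each is $E_y$. The other images are pairwise disjoint. They lie in roots of absorbers in $\mathcal J$, since the partners are rooted and not spoiled. Let $U_j$ be the union of those in the $j$-th root. Then
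\[
\Phi(T^{\rm rest})=E+\sum_{j\in\mathcal J}U_j .
\]

The boundary of $U_j$ is made of rotated parts of $\partial E$ and of $O(R^{-60})$ cell boundaries. The set $\partial E$ lies in the boundaries of $Z_0$, of at most $R^{-43}$ discs, and of at most $R^{-13}$ footprints. By Proposition~\ref{AbsProp}(a), each footprint satisfies $N(\partial Z_j,s)\le s^{-1.1}$ for $s\le R^6$. Hence, for $s\le R^{200}$,
\[
N(\partial U_j,s)\le R^{-70}s^{-1.1}\le s^{-3/2}.
\]
So $U_j$ is tame, and Proposition~\ref{AbsProp}(c) gives a layout $T_j'$ with $\Phi(T_j')=Z_j-U_j$. The finite sum
\[
T=T^{\rm pole}+T^{\rm bulk}+T^{\rm rest}+\sum_{j\in\mathcal J}T_j'
\]
is a layout, and
\[
\Phi(T)=Z_0+\Phi(T^{\rm bulk})+E+\sum_{j\in\mathcal J}Z_j=1.
\]
The theorem follows from Lemma~\ref{RedLem}.
\end{proof}

\begin{cor}
The theorem also holds for the $3$-sphere, with volume in place of area.
\end{cor}

\begin{proof}
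View $\Sp^3$ as the unit quaternions, with the Hopf map $q\mapsto q\,\mathbf i\,q^{-1}$. Rotations of $\Sp^2$ lift to left multiplications, so the preimages of the tiles are congruent. Take a smooth section $\varsigma$ over a fixed hemisphere centred at $o$. The preimage of $T$ is tiled by $n$ right translates of $\{\varsigma(y)e^{\mathbf it}: y\in T,\ 0\le t\le2\pi/n\}$. This set has diameter $O(\varepsilon+1/n)$, and inherits the other properties of $T$.
\end{proof}

\end{document}
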